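# Regularization of meromorphic actions

Claude

*Autonomous unpublished manuscript*

**AMS Classification.** 32H04, 32M05, 32C15, 32S45.

**Key words.** Meromorphic Action – Holomorphic Groupoid – Modification – Meromorphic Quotient – Group of Bimeromorphic Maps.

**Abstract.** We prove Weil's regularization theorem for arbitrary complex spaces. Every meromorphic action of a connected complex Lie group, or of a holomorphic groupoid with connected source fibers, becomes holomorphic on a properly bimeromorphic model. No compactness, algebraicity, Kähler or quasi-properness hypothesis is needed. We deduce a meromorphic quotient theorem for a class of relations which need not be quasi-proper. For a compact complex manifold, we show that every locally compact group acting faithfully and continuously by bimeromorphic maps is a Lie group. If the canonical bundle is pseudo-effective, or the algebraic dimension is zero, the full group of bimeromorphic maps is a complex Lie group.

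## FOREWORD

**About making a meromorphic action holomorphic**

**The algebraic case.** Weil [W.55] proved that a rational action of a connected algebraic group is regular on some birational model; see [Z.95], [K.18] for modern proofs. His model is not complete. Complete models come from Sumihiro [Su.74] for linear groups and from Brion [Br.22] in general. Huckleberry and Zaitsev [HZ.96] treated Lie groups acting on algebraic varieties. Hanamura [Ha.88] showed that the birational group of a non-uniruled variety is, on a suitable model, a locally algebraic group. These results rely on linear systems or on bounds for degrees.

**The Kähler case.** Here the compactness of the components of the cycle space replaces the bound on degrees. It underlies Fujiki's work on automorphisms and bimeromorphic maps [F.78], [F.81].

**The general case.** Neither tool is available. The closest result we know is that of Pillay and Scanlon [PS.03]. They compactify meromorphic groups acting on themselves, using model theory and the structure of these groups.

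## Introduction

In [BM.23], Barlet and Magnússon use cycles of finite type to flatten non-proper maps and to construct meromorphic quotients. Group actions are one of their main motivations. Their theorems require strong quasi-properness, and this fails for very simple meromorphic actions.

**Example.** Let $G=\mathbb C$ be a dense subgroup of a two-dimensional torus $T$. Let $X$ be the blow-up of $T$ at $0$, with exceptional curve $F$. Then $G$ acts meromorphically on $X$. Project the graph of the action onto the source factor $X$. For $g\ne0$, the fiber over $-g$ has $\{g\}\times F$ as an irreducible component. Every open set contains such points with $g$ arbitrarily large, so the projection is nowhere quasi-proper.

Moreover, $G$ acts holomorphically on no modification of $X$. Indeed, the center of such a modification in $T$ would be a proper $G$-stable analytic subset containing $0$.

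So there are two problems.

1. How can a single modification control a graph whose fibers have components escaping to infinity?
2. How can we perform the necessary contractions without linear systems or Kähler classes?

For the first, we resolve the action only at the generic point of each fiber. This needs no boundedness, and the composition law makes the process stop after two steps. For the second, we show that the resulting space maps properly onto the space given by Weil's gluing. This yields our main result; the definitions are in II.1.

**Theorem A (Regularization Theorem).** *Let $\mathcal G$ be a holomorphic groupoid over $B$ with connected source fibers, acting meromorphically on an irreducible complex space $X$ over $B$. Then there are a complex manifold $Y$ over $B$, with a holomorphic action of $\mathcal G$, and an equivariant bimeromorphic map $X\dashrightarrow Y$ over $B$. It may be chosen to be an open embedding on a given smooth open subset $X^\circ$ which is stable and on which the action is holomorphic.*

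Bimeromorphic maps are always proper here. So $Y$ is compact, or proper over $B$, whenever $X$ is. When $B$ is a point, $\mathcal G$ is any connected complex Lie group. We then get Weil's theorem and equivariant completion together, for all complex spaces. When $\mathcal G$ is an equivalence relation, we get the quotient theorem III.1.1.

Now let $X$ be a compact connected complex manifold, and let $\operatorname{Bim}(X)$ be its group of bimeromorphic self-maps. Let $\Gamma$ be a topological group. Call a homomorphism $\rho:\Gamma\to\operatorname{Bim}(X)$ **somewhere continuous** if there are a neighborhood $N$ of the identity and a non-empty open set $U\subset X$ such that:

- each $\rho(\gamma)$, $\gamma\in N$, is holomorphic on $U$;
- the resulting map $N\times U\to X$ is continuous.

**Theorem B.** *Let $\Gamma$ be a topological group which is a Baire space, and let $\rho:\Gamma\to\operatorname{Bim}(X)$ be somewhere continuous. Then an open subgroup of $\Gamma$ acts continuously by automorphisms on a compact manifold bimeromorphic to $X$. If $\Gamma$ is compact modulo its identity component, this holds for $\Gamma$ itself. If $\Gamma$ is locally compact and $\rho$ is injective, then $\Gamma$ is a Lie group.*

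**Theorem C.** *Assume that $K_X$ is pseudo-effective, or that $X$ has algebraic dimension zero. Then $\operatorname{Bim}(X)$ is a complex Lie group with countably many components. Its identity component is $\operatorname{Aut}^0(Y)$ for some compact manifold $Y$ bimeromorphic to $X$.*

Theorem C covers every compact manifold of non-negative Kodaira dimension. By Ou's theorem [O.25], it also covers every non-uniruled compact Kähler manifold.

**Comment.** We do not treat arbitrary meromorphic equivalence relations: the groupoid in Theorem A is holomorphic on the base. Nor do we decide whether Theorem C holds for every non-uniruled non-Kähler manifold.

Several ingredients are classical. The gluing in II.3 is Weil's. Adding up the translates of an ideal goes back at least to Sumihiro. Algebraic versions of the content of an ideal appear in Raynaud–Gruson [RG.71] and Rydh [Ry.16]. The passage from a topological group to a complex one by Zariski closure is in the spirit of [HZ.96].

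Chapter I studies meromorphic maps which are defined at the generic point of every fiber. Chapter II proves Theorem A. Chapter III gives the applications.

**Terminology and Notations.**

- Complex spaces are reduced, Hausdorff and countable at infinity. Modifications are proper.
- A meromorphic map has an analytic graph which is a modification of its source. It is *bimeromorphic* if the graph is also a modification of its target.
- $\operatorname{Dom}f$ is the largest open set on which $f$ is holomorphic. When the source is normal, its complement is analytic of codimension at least two.
- A map $f$ is *dominant* if the inverse image in $\operatorname{Dom}f$ of every nowhere dense analytic subset is nowhere dense.
- A *submersion* is locally a projection $P\times T_0\to T_0$, with $P$ a polydisc. It is *connected* if its fibers are non-empty and connected. For a submersion $u$ we have $\operatorname{Dom}(f\circ u)=u^{-1}(\operatorname{Dom}f)$, because the graph of $f\circ u$ is the pull-back of that of $f$.
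- $f^*J$ denotes the inverse image ideal.
- A *tower* over an irreducible normal space $W$ is a sequence $(W_j,J_j)_{j\ge0}$ with $W_0=W$, where $W_{j+1}\to W_j$ is the normalized blow-up of a non-zero coherent ideal $J_j$. Over each compact subset of $W$, all but finitely many $J_j$ must be the unit ideal. The limit $W_\infty\to W$ is a modification.

We use the following two theorems.

**Chow Lemma** ([H.75], the flattening theorem and Corollary 2). *For every modification $W'\to W$ there is a tower such that $W_\infty\to W$ factors through $W'$. Its ideals may be taken trivial over a smooth open set above which $W'\to W$ is an isomorphism.*

The second sentence is needed only for the assertion about $X^\circ$.

**Functorial Resolution** ([T.12], §5). *Complex spaces have resolutions of singularities which are isomorphisms over the smooth locus and which commute with submersions.*

# Chapter I. Generically defined maps

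## 1. The content of an ideal

**Lemma I.1.1.** *Let $u:\Omega\to T$ be a connected submersion and $J$ a coherent ideal on $\Omega$.*

*(i) There is a unique coherent ideal $c(J)$ on $T$, the **content** of $J$, with the following property. For every $\omega\in\Omega$ and every ideal $\mathfrak b\subset\mathcal O_{T,x}$, where $x=u(\omega)$,*
$$J_\omega\subset\mathfrak b\,\mathcal O_{\Omega,\omega}\iff c(J)_x\subset\mathfrak b .$$

*(ii) The content commutes with every base change $T'\to T$.*

*(iii) If $T$ is normal and $c(J)_x$ is principal and non-zero, then $J_\omega=c(J)_x\mathcal O_{\Omega,\omega}$ for some $\omega$ over $x$.*

**Proof.** Take a chart $P\times T_0$ on which $J$ has generators
$$F_i(v,x)=\sum_\alpha F_{i,\alpha}(x)\,v^\alpha .$$
The $F_{i,\alpha}$ generate a coherent ideal $\mathfrak a$ on $T_0$, because increasing sequences of coherent ideals are locally stationary.

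Fix $(v,x)$ and $\mathfrak b$. By Krull's theorem, $F_i\in\mathfrak b\,\mathcal O_{(v,x)}$ if and only if, for every $k$, the holomorphic map
$$P\to\mathcal O_{T,x}/(\mathfrak b+\mathfrak m_x^k),\qquad v'\mapsto F_i(v',\cdot),$$
vanishes near $v$. The target is finite-dimensional, so this means that all Taylor coefficients of the map vanish. By Krull's theorem again, the condition for all $i$ is equivalent to $\mathfrak a_x\subset\mathfrak b$.

In particular the condition is locally constant along the fiber, hence constant. So $\mathfrak a_x$ is the smallest ideal satisfying it, whatever the chart. This proves (i). Taylor coefficients commute with base change, which proves (ii).

For (iii), write $c(J)_x=(\varphi)$. After shrinking the chart, $F_i=\varphi F_i'$. Since $\varphi$ is not a zero divisor, the coefficients of the $F_i'$ generate the unit ideal. Hence $F_i'(v,x)\ne0$ for some $i$ and $v$. Take $\omega=(v,x)$. ∎

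**Remark.** By (i), the content can be computed on any open subset of $\Omega$ which is still a connected submersion over $T$. Its zero set consists of the points whose whole fiber lies in the zero set of $J$.

## 2. Lifting to a tower

In this section $T$ and $W$ are irreducible and normal, and $\Omega\to T$ is a connected submersion.

**Definition I.2.1.** A meromorphic map $f:\Omega\dashrightarrow W$ is **generically defined** if $\operatorname{Dom}f$ meets every fiber of $\Omega\to T$.

In that case $\operatorname{Dom}f$ is Zariski open and dense in every fiber. So $\operatorname{Dom}f\to T$ is again a connected submersion.

**Proposition I.2.2.** *Let $f:\Omega\dashrightarrow W$ be dominant and generically defined, and let $(W_j,J_j)$ be a tower over $W$. Put $T_0=T$. Define inductively:*

- *the map $f_j:\Omega\times_TT_j\dashrightarrow W_j$ induced by $f$;*
- *the ideal $c_j=c(f_j^*J_j)$, computed on $\operatorname{Dom}f_j$;*
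- *the normalized blow-up $T_{j+1}$ of $c_j$.*

*Then every $f_j$ is generically defined, $(T_j,c_j)$ is a tower, and $f_\infty:\Omega\times_TT_\infty\dashrightarrow W_\infty$ is generically defined.*

**Proof.** Assume that $f_j$ is generically defined. Then $c_j$ is defined, and it is non-zero because $f_j$ is dominant.

Pull $\operatorname{Dom}f_j$ back to $T_{j+1}$. By I.1.1 (ii), the pull-back of $J_j$ has invertible content. By I.1.1 (iii), it is invertible at some point $\omega$ of every fiber. Near $\omega$ the map lifts to the blow-up of $J_j$. It then lifts to $W_{j+1}$, since its source is normal and it is dominant. So $f_{j+1}$ is generically defined.

Let $K\subset T$ be compact. Choose a compact set $L\subset\Omega$ whose interior meets every fiber over $K$. The image $L'\subset W$ of the graph of $f$ over $L$ is compact. So there is $j_0$ such that $J_j$ is trivial over a fixed neighborhood of $L'$ for all $j\ge j_0$.

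Let $j\geq j_0$ and let $x\in T_j$ lie over $K$. By density, some $\omega\in\operatorname{Dom}f_j$ over $x$ lies over the interior of $L$. Then $f_j(\omega)$ lies over $L'$, so $c_j$ is trivial at $x$. Hence $(T_j,c_j)$ is a tower.

Finally, apply this with $K$ a compact neighborhood of a given point. Near such an $\omega$, the map $f_\infty$ coincides with $f_{j_0}$. So $f_\infty$ is generically defined. ∎

# Chapter II. The Regularization Theorem

## 1. Definitions

A **holomorphic groupoid** over a connected manifold $B$ is a groupoid whose arrows form a complex manifold $\mathcal G$, whose structure maps are holomorphic, and whose source and target maps $s,t:\mathcal G\to B$ are submersions. The product $hg$ is defined when $s(h)=t(g)$, and units are written $1$. We always assume that the fibers of $s$ are connected.

Examples are connected complex Lie groups, smooth families of such groups, and the relation $M\times_NM$ of a connected submersion of manifolds $M\to N$.

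For an irreducible space $p:X\to B$, put
$$\mathcal G*X=\{(g,x)\ /\ s(g)=p(x)\},\qquad \mathcal G_x=s^{-1}(p(x)).$$
Then $\mathcal G*X\to X$ is a connected submersion. We regard $\mathcal G*X$ as a space over $B$ by means of $t$. The map
$$\mu:\mathcal G*\mathcal G*X\to\mathcal G*X,\qquad (h,g,x)\mapsto(hg,x),$$
is a submersion. Indeed, $(h,g,x)\mapsto((hg,x),(g,x))$ identifies it with a projection of $(\mathcal G*X)\times_X(\mathcal G*X)$.

**Definition II.1.1.** A **meromorphic action** is a meromorphic map $a:\mathcal G*X\dashrightarrow X$ over $B$, written $(g,x)\mapsto gx$, such that:

1. $A(g,x)=(g^{-1},gx)$ is a bimeromorphic involution of $\mathcal G*X$;
2. $h(gx)=(hg)x$ on a dense open subset of $\mathcal G*\mathcal G*X$.

By a **model** we mean a normal modification of $X$. For two models $T,W$, the action induces a dominant meromorphic map
$$a_{T,W}:\mathcal G*T\dashrightarrow W .$$
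We say that $T$ is **adapted to** $W$ when $a_{T,W}$ is generically defined over $T$.

**Lemma II.1.2.** *Let $T,T',T''$ be models. If $(g,x)\in\operatorname{Dom}a_{T,T'}$ and $(h,gx)\in\operatorname{Dom}a_{T',T''}$, then $(hg,x)\in\operatorname{Dom}a_{T,T''}$ and $(hg)x=h(gx)$.*

**Proof.** Near $(h,g,x)$ the composed map is holomorphic, and it agrees with $a_{T,T''}\circ\mu$ on a dense set. So $(h,g,x)$ lies in
$$\operatorname{Dom}(a_{T,T''}\circ\mu)=\mu^{-1}(\operatorname{Dom}a_{T,T''}).\qquad ∎$$

## 2. A model adapted to itself

**Proposition II.2.1.** *There is a model $Z$ which is adapted to itself. It may be chosen isomorphic to $X$ over $X^\circ$.*

**Proof.** We may assume that $X$ is normal.

*First step.* By the Chow Lemma, there is a tower over $\mathcal G*X$ whose limit maps holomorphically to the graph of $a$. Apply I.2.2 to this tower and to the identity map of $\mathcal G*X$. We obtain a tower $(X_j,I_j)$ over $X$ whose limit $X'$ is adapted to $X$.

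*Second step.* Apply I.2.2 to $a_{X',X}$ and to the tower $(X_j,I_j)$. We obtain a tower $(T_j,c_j)$ over $T_0=X'$ such that $T_j$ is adapted to $X_j$ and
$$c_j=c\big(a_{T_j,X_j}^*I_j\big).$$
Its limit $Z$ is adapted to $X_\infty=X'=T_0$. Write $\pi_j:Z\to T_j$ for the projection. The ideal $\pi_j^*c_j$ is invertible, because $\pi_j$ factors through $T_{j+1}$.

**Claim.** *If $Z$ is adapted to $T_j$, then $c(a_{Z,T_j}^*c_j)=\pi_j^*c_j$.*

Put $b=a_{Z,T_j}$. Fix $z\in Z$ and an ideal $\mathfrak b\subset\mathcal O_{Z,z}$. Choose $g$ with $(g,z)\in\operatorname{Dom}b$, and then $h$ with $(h,gz)\in\operatorname{Dom}a_{T_j,X_j}$. By II.1.2, near $(h,g,z)$ we have
$$a_{T_j,X_j}(h,b(g,z))=a_{Z,X_j}(hg,z).$$
Let $J$ be the inverse image of $I_j$ by this map. The following conditions are equivalent:

- $b^*c_j\subset\mathfrak b\mathcal O$ at $(g,z)$;
- $J\subset\mathfrak b\mathcal O$ at $(h,g,z)$;
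- $a_{Z,X_j}^*I_j\subset\mathfrak b\mathcal O$ at $(hg,z)$;
- $(\pi_j^*c_j)_z\subset\mathfrak b$.

The first equivalence is I.1.1 after base change along $b$. The second holds because $\mu$ is a submersion over $Z$. The third is I.1.1 after base change along $\pi_j$. By I.1.1 (i), this proves the Claim.

*Third step.* Apply I.2.2 to $a_{Z,T_0}$ and to the tower $(T_j,c_j)$. By the Claim and induction on $j$, every ideal of the resulting tower over $Z$ is invertible. So all its blow-ups are the identity of $Z$. Hence $Z$ is adapted to $T_\infty=Z$.

Finally, choose the first tower trivial over $\mathcal G*X^\circ$. Then the $I_j$ are trivial over $X^\circ$. So are the $c_j$, because $X^\circ$ is stable. ∎

## 3. The contraction

Let $Z$ be adapted to itself, with structure map $p:Z\to B$. Write $D=\operatorname{Dom}a_{Z,Z}$, and keep the letter $A$ for the involution of $\mathcal G*Z$. Put
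$$E=\{(g,z)\in D\ /\ (g^{-1},gz)\in D\}.$$

The complement of $E$ is the image, by a proper projection of the graph of $A$, of an analytic subset. So $E$ is Zariski open and dense. Its image $Z^*$ in $Z$ is Zariski open and dense, by the Remark following I.1.1.

For $z\in Z$, let $D_z$ and $E_z$ be the corresponding subsets of $\mathcal G_z$. Then $D_z$ is dense and connected, and so is $E_z$ when $z\in Z^*$. The identity $A\circ A=\mathrm{id}$ and II.1.2 give the following rules.

- If $(g,z)\in E$, then $(g^{-1},gz)\in E$ and $g^{-1}(gz)=z$. In particular $gz\in Z^*$.
- If $(g,z)\in E$ and $(h,gz)\in E$, then $(hg,z)\in E$.
- If $z\in Z^*$, then $(1,z)\in E$ and $1z=z$.

**Lemma II.3.1.** *For every $z\in Z$ there is $g\in D_z$ with $gz\in Z^*$.*

**Proof.** Choose $l_0\in D_z$ and $k\in D_{l_0z}$, and put $g=kl_0$. By II.1.2, $g\in D_z$. Put $y=gz$.

The set of $l\in D_z$ with $(gl^{-1},lz)\in D$ is Zariski open in $D_z$ and contains $l_0$. So it is dense in $\mathcal G_z$. The set of $l\in\mathcal G_z$ with $lg^{-1}\in D_y$ is open and dense as well.

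Take $l$ in both sets and put $h=lg^{-1}$. Then $(h,y)\in D$, and $hy=lz$ by II.1.2. Also $(h^{-1},hy)=(gl^{-1},lz)\in D$. Thus $(h,y)\in E$. ∎

**Proposition II.3.2.** *There are a normal complex space $Y$ over $B$, with a holomorphic action of $\mathcal G$, and an equivariant modification $\psi:Z\to Y$ which is an open embedding on $Z^*$.*

**Proof.** On $\mathcal G*Z^*$, write $(g,z)\sim(g',z')$ when
$$t(g)=t(g'),\qquad (g'^{-1}g,z)\in E,\qquad (g'^{-1}g)z=z'.$$
By the three rules this is an equivalence relation. Let $\kappa:(g,z)\mapsto[g,z]$ be the map onto the quotient set $Y$. It is a set over $B$ by means of $t$.

*Charts.* Through every arrow passes a local bisection. This is a holomorphic section $\beta:U\to\mathcal G$ of $s$ such that $t\circ\beta$ is an open embedding. Define
$$\iota_\beta:Z^*\cap p^{-1}(U)\to Y,\qquad z\mapsto[\beta(p(z)),z].$$
This map is injective. If $t(g)\in t(\beta(U))$, let $\beta_g$ be the point of $\beta(U)$ with target $t(g)$. Then $[g,z]$ is in the image of $\iota_\beta$ exactly when $\beta_g$ exists and $(\beta_g^{-1}g,z)\in E$. This is an open condition, and when it holds
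$$\iota_\beta^{-1}[g,z]=(\beta_g^{-1}g)z$$
is holomorphic in $(g,z)$.

So the $\iota_\beta$ form an atlas. The map $\kappa$ is holomorphic and has a local section through every point. In particular it is open, and $Y$ is second countable.

*Separation.* Points over distinct points of $B$ are separated. Let $[g,z]$ and $[g',z']$ lie over the same point $b$. By density there is $h\in s^{-1}(b)$ with $(hg,z)\in E$ and $(hg',z')\in E$. The two points are then $[h^{-1},(hg)z]$ and $[h^{-1},(hg')z']$. They lie in one chart, given by a bisection through $h^{-1}$. So $Y$ is Hausdorff, and it is a normal complex space.

*The action.* Put $k[g,z]=[kg,z]$. This is a well-defined action. It is holomorphic because $\kappa$ has local sections.

*The map $\psi$.* Let $D^*=\{(g,z)\in D\ /\ gz\in Z^*\}$. This open set maps onto $Z$ by II.3.1. The map
$$\Psi:D^*\to Y,\qquad (g,z)\mapsto[g^{-1},gz],$$
is holomorphic, and it equals $[1,z]$ on $E$.

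The set $E\times_ZE$ is dense in $D^*\times_ZD^*$, and $Y$ is Hausdorff. Hence $\Psi(g,z)$ does not depend on $g$. As $D^*\to Z$ is a surjective submersion, $\Psi$ descends to a holomorphic map $\psi:Z\to Y$.

On $Z^*$ we have $\psi(z)=[1,z]$, which is an open embedding. On $E$ we have $\psi(gz)=g\psi(z)$, so $\psi$ is equivariant.

*Properness.* Let $\Lambda$ be the graph of $a_{Z,Z}$. We claim that, for $(g,z)\in\mathcal G*Z^*$ and $w\in Z$,
$$\psi(w)=[g,z]\ \Longrightarrow\ ((g,z),w)\in\Lambda.\tag{$*$}$$
Choose $w_n\in Z^*$ tending to $w$. A local section of $\kappa$ gives $(g_n,z_n)\to(g,z)$ with $[g_n,z_n]=[1,w_n]$. This means that $(g_n,z_n)\in E$ and $g_nz_n=w_n$. Since $\Lambda$ is closed, $(*)$ follows.

Every compact subset of $Y$ lies in $\kappa(L)$ for some compact set $L$. Since $\Lambda$ is proper over $\mathcal G*Z$, the implication $(*)$ shows that $\psi$ is proper. Its image is closed and contains the dense set $\kappa(E)$, so $\psi$ is surjective.

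Applied to $(1,z)$, the implication $(*)$ gives $\psi^{-1}(\psi(z))=\{z\}$ for $z\in Z^*$. So $\psi$ is an isomorphism outside the nowhere dense analytic set $\psi(Z\setminus Z^*)$. ∎

## 4. Proof of the main theorem

**Proof of Theorem A.** Propositions II.2.1 and II.3.2 give equivariant modifications
$$X\leftarrow Z\rightarrow Y,$$
and the action on $Y$ is holomorphic. This action is an isomorphism between the pull-backs of $Y$ by the submersions $s$ and $t$. It therefore lifts to the functorial resolution of $Y$, and we replace $Y$ by that resolution.

Finally, $X^\circ$ is identified with a smooth open subset of $Z^*$. So it embeds in $Y$. ∎

# Chapter III. Applications

## 1. Meromorphic quotients

Let $M\to N$ be a connected submersion of connected manifolds, and let $X\to M$ be an irreducible space. The graph of a meromorphic action of $M\times_NM$ on $X$ is an analytic subset $R\subset X\times X$. It is a meromorphic equivalence relation lifting the one defined by $M\to N$.

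**Theorem III.1.1.** *There are a manifold $Q$ over $N$ and a bimeromorphic map $X\dashrightarrow M\times_NQ$ over $M$ which transforms $R$ into the relation defined by the projection $M\times_NQ\to Q$.*

**Proof.** Take $Y$ as in Theorem A. Choose holomorphic sections $\sigma_i:N_i\to M$ over an open covering of $N$, and put $Q_i=\sigma_i^*Y$. The action identifies the part of $Y$ over $N_i$ with $M\times_NQ_i$. It also gives isomorphisms between $Q_i$ and $Q_j$ over $N_i\cap N_j$, and these satisfy the cocycle condition.

So the $Q_i$ glue to a space $Q$ with $Y\simeq M\times_NQ$. This space is smooth because $Y$ is. ∎

**Remark.** The projection onto $Q$ is a connected submersion, so it is geometrically $f$-flat in the sense of [BM.23]. Yet $R$ may be nowhere quasi-proper. For instance, take $M=\mathbb C$ and $N$ a point. Let $X$ be the blow-up of $\mathbb C\times\mathbb P_1$ at points $(n,y_n)$, $n\in\mathbb N$, with $(y_n)$ dense.

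## 2. Holomorphic families of bimeromorphic maps

From now on $X$ is a compact connected manifold of dimension $n$.

**Definition III.2.1.** Let $S$ be a connected manifold. A family $(f_s)_{s\in S}$ in $\operatorname{Bim}(X)$ is **holomorphic** if there is a bimeromorphic self-map $F$ of $S\times X$ over $S$ such that $\operatorname{Dom}F$ meets every $\{s\}\times X$, and $F(s,x)=(s,f_s(x))$ on $\operatorname{Dom}F$.

The map $F$ is locally biholomorphic wherever it is holomorphic and $df_s$ is invertible. This happens at the generic point of every fiber. Hence inverses, products and bimeromorphic conjugates of holomorphic families are holomorphic. So are pull-backs by holomorphic maps $S'\to S$: take the component of the pulled-back graph which dominates $S'\times X$.

**Lemma III.2.2.** *Let $(f_s)$ be an injective holomorphic family on a ball, with $f_0=\mathrm{id}$. Assume that $f_sf_t=f_{m(s,t)}$ for a holomorphic germ $m$ at $(0,0)$. Then there are a compact manifold $Y$ bimeromorphic to $X$ and a connected complex Lie group $G$ acting holomorphically on $Y$. Near the identity of $G$, this action is the conjugate of the family $(f_s)$.*

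**Proof.** By injectivity, $m$ is associative with unit $0$. The implicit function theorem provides inverses. So $m$ defines a local complex Lie group. By Lie's third theorem, this is the germ of a simply connected complex Lie group $G$.

By the monodromy principle ([C.46], Chapter II, §VII), the local homomorphism extends to a homomorphism $\rho:G\to\operatorname{Bim}(X)$. Near $g_0$ we have $\rho(g)=f_{gg_0^{-1}}\,\rho(g_0)$, so the family $\rho$ is holomorphic. It is therefore a meromorphic action, and Theorem A applies. ∎

**Lemma III.2.3.** *The group $\operatorname{Bim}(X)$ is the union of countably many injective holomorphic families.*

**Proof.** The space $\mathcal C_n(X\times X)$ of compact cycles is a complex space [B.75]. It is second countable, and its irreducible cycles form an open subset ([BM.23], III.2, IV.2.3 and IV.6.1).

The degrees of a cycle over the two factors are integers given by integrals of smooth forms, so they are locally constant. The graphs of bimeromorphic maps are the irreducible cycles whose two degrees are $1$. They therefore form an open subset. We stratify it into countably many connected manifolds $S$.

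Let $\Lambda\subset S\times X\times X$ be the graph of the family of cycles over one such $S$. It has pure dimension $\dim S+n$ and is proper over $S$, with irreducible fibers of dimension $n$. So it is irreducible.

Each projection $\Lambda\to S\times X$ is proper, and its fiber over $(s,x)$ is a single point for every $s$ and generic $x$. It thus has degree one and is a modification. As $S\times X$ is normal, the projection is an isomorphism near each of these fibers. So the family is holomorphic. ∎

## 3. Topological groups

**Proof of Theorem B.** We may take $N$ open.

*First step: a finite-dimensional parametrization.* Let $(f_s)_{s\in S}$ be one of the families of III.2.3, and let $K\subset S$ be compact. Let $N_K$ be the set of $\gamma\in N$ such that $\rho(\gamma)=f_{\sigma(\gamma)}$ for some $\sigma(\gamma)\in K$.

Suppose that a net $\gamma_i$ in $N_K$ tends to $\gamma\in N$, and that $\sigma(\gamma_i)\to s$. At generic points of $U$ we get $\rho(\gamma)x=f_s(x)$, so $\rho(\gamma)=f_s$. Hence $N_K$ is closed in $N$ and $\sigma$ is continuous on it.

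Countably many sets $N_K$ cover $N$, so one of them has an interior point. Thus there are a non-empty open set $W\subset\Gamma$, an injective holomorphic family $(f_s)_{s\in S}$, and a continuous map $\sigma:W\to S$ with $\rho(\gamma)=f_{\sigma(\gamma)}$ on $W$.

Choose such data with $\dim S$ minimal. Then:

$(**)$ If $W'\subset W$ is open and non-empty, and $S'\subset S$ is open, connected and contains $\sigma(W')$, then no proper analytic subset of $S'$ contains $\sigma(W')$.

Otherwise, take such a subset of least dimension. The set $\sigma(W')$ meets its smooth part. A component of this smooth part would then give data of smaller dimension.

After a left translation, we may assume that $W$ contains the identity $e$. Write $\sigma(e)=0$, so that $f_0=\mathrm{id}$.

*Second step: the group law.* Consider the set
$$H=\{(s,t,u)\ /\ f_sf_t=f_u\}.$$
It is analytic near the origin. Indeed, the equality may be tested on a small open subset of $X$ where both sides depend holomorphically on all the variables.

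The projection of $H$ to $(s,t)$ is injective. After shrinking, it is therefore a finite map to $P\times P$, where $P$ is a ball around $0$. Its image is analytic and contains $\sigma(W')\times\sigma(W')$ for some neighborhood $W'$ of $e$. Applying $(**)$ to each variable in turn, we see that the image is all of $P\times P$.

A finite bijective holomorphic map onto a manifold is biholomorphic. So $u=m(s,t)$ with $m$ holomorphic, and III.2.2 gives $Y$ and $G$. A small neighborhood of $e$ maps continuously into $G$. The open subgroup $\Gamma_0$ that it generates acts continuously on $Y$ by automorphisms.

*Third step: the remaining assertions.* If $\Gamma$ is compact modulo its identity component, then $\Gamma_0$ has finite index. Let $\gamma_1=e,\dots,\gamma_k$ represent the cosets $\Gamma_0\gamma$. Let $Y_1\subset Y^k$ be the closure of the image of
$$y\mapsto(\rho(\gamma_i)y)_i .$$
It is a modification of $Y$.

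For $\gamma\in\Gamma$, write $\gamma_i\gamma=\delta_i\gamma_{\pi(i)}$ with $\delta_i\in\Gamma_0$ and $\pi$ a permutation. The automorphism $(y_i)\mapsto(\delta_iy_{\pi(i)})$ of $Y^k$ preserves $Y_1$ and induces $\rho(\gamma)$ on it. This action is continuous. It lifts to the functorial resolution of $Y_1$, on which the complex Lie group $\operatorname{Aut}(Y_1)$ acts holomorphically.

Finally, suppose that $\Gamma$ is locally compact and $\rho$ is injective. Then $\Gamma_0$ embeds continuously in the Lie group $\operatorname{Aut}(Y)$. So $\Gamma_0$, and hence $\Gamma$, is a Lie group ([Bo], Chapter III, §8.2). ∎

## 4. The Lie group $\operatorname{Bim}(X)$

For a holomorphic family $(f_s)$ and a vector $\xi\in T_sS$, put
$$v_\xi=(\partial_\xi f)\circ f_s^{-1}.$$
With $g_s=f_s^{-1}$, differentiating $g_s\circ f_s=\mathrm{id}$ gives
$$v_\xi=-(dg_s)^{-1}\,\partial_\xi g.\tag{@}$$

This formula defines a meromorphic vector field on $S\times X$, holomorphic at the generic point of every fiber. So $v_\xi$ is a meromorphic vector field on $X$. It is unchanged if the family is multiplied on the right by a fixed element of $\operatorname{Bim}(X)$. Let $\mathfrak b(X)$ be the vector space spanned by all the $v_\xi$, for all holomorphic families.

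**Lemma III.4.1.** *Under either hypothesis of Theorem C, the space $\mathfrak b(X)$ is finite-dimensional.*

**Proof.** Any $n+1$ meromorphic vector fields are dependent over the field of meromorphic functions. This settles the case of algebraic dimension zero.

Assume that $K_X$ is pseudo-effective. Then there is a measure $\nu$ which is locally of the form $e^\varphi|dz|^2$, with $\varphi$ plurisubharmonic and not identically $-\infty$.

For $g\in\operatorname{Bim}(X)$, the pull-back of $\nu$ by $g^{-1}$ has the same form, since plurisubharmonic functions extend across codimension two. Write $\varphi'$ for its local weights. On $\operatorname{Dom}g$ we get, locally,
$$\varphi=\varphi'\circ g+\log|\operatorname{Jac}g|^2\le\log|\operatorname{Jac}g|^2+O(1).$$

So along each prime divisor $H$, the order of $\operatorname{Jac}g$ is at most the generic Lelong number $\lambda_H$ of $\tfrac12\varphi$. By Siu's theorem [S.74], the set where the Lelong number is at least $1$ is a proper analytic subset. Hence
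$$\Delta=\sum_H\lfloor\lambda_H\rfloor H$$
is a finite divisor. It does not depend on $g$.

Consider a holomorphic family. For $s$ outside a proper analytic subset of $S$, the indeterminacy set of $F^{-1}$ has codimension at least two in $\{s\}\times X$. For these $s$, formula (@) and Cramer's rule give
$$v_\xi\in V:=H^0(X,T_X\otimes\mathcal O(\Delta)).$$
For the other values of $s$, the field $v_\xi$ is a uniform limit of elements of $V$ on a small open set. Since $V$ is finite-dimensional, $v_\xi\in V$ in this case too. ∎

**Proof of Theorem C.** Choose a basis $v_1,\dots,v_d$ of $\mathfrak b(X)$ consisting of fields $v_\xi$. Restricting to discs and translating, we find one-parameter holomorphic families $f^{(i)}_\lambda$, with $f^{(i)}_0=\mathrm{id}$ and derivative $v_i$ at $0$. Put
$$F_t=f^{(1)}_{t_1}\cdots f^{(d)}_{t_d}.$$

The associated linear maps $\omega_t:\mathbb C^d\to\mathfrak b(X)$, $\xi\mapsto v_\xi$, depend holomorphically on $t$, as one sees by evaluating at finitely many generic points. Since $\omega_0$ is an isomorphism, we may shrink the parameter ball so that every $\omega_t$ is one. The same evaluations show that $t\mapsto F_t$ is injective near $0$.

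**Claim.** *If $(g_s)$ is a holomorphic family on a ball with $g_0=\mathrm{id}$, then $g_s=F_{t(s)}$ near $0$ for a holomorphic germ $t(s)$.*

Let $w(\lambda,s)\in\mathfrak b(X)$ be the field of the family $\lambda\mapsto g_{\lambda s}$. For small $s$, solve
$$\frac{\partial t}{\partial\lambda}=\omega_t^{-1}\big(w(\lambda,s)\big),\qquad t(0,s)=0,\qquad|\lambda|<2 .$$
The solution is holomorphic in $(\lambda,s)$.

For generic $x$, the curves $\lambda\mapsto F_{t(\lambda,s)}(x)$ and $\lambda\mapsto g_{\lambda s}(x)$ solve the same holomorphic differential equation near $\lambda=0$, with the same initial value. So the two families agree for small $\lambda$, and then for all $\lambda$ by analytic continuation. Taking $\lambda=1$ proves the Claim.

Apply the Claim to the family $F_sF_t$. This gives the hypothesis of III.2.2, and hence $Y$ and $G$. We identify $\operatorname{Bim}(X)$ with $\operatorname{Bim}(Y)$.

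For any holomorphic family, the Claim shows that $g_sg_{s_0}^{-1}$ comes from $G$, holomorphically in $s$, when $s$ is near $s_0$. The parameter space is connected, so the family lies in one coset of the image of $G$. We draw three consequences.

- The group $\operatorname{Aut}^0(Y)$ is itself a holomorphic family containing the identity. So it equals the image of $G$.
- For $f\in\operatorname{Bim}(Y)$, the family $(fhf^{-1})_{h\in\operatorname{Aut}^0(Y)}$ is holomorphic and contains the identity. So $\operatorname{Aut}^0(Y)$ is normal, and conjugation by $f$ is holomorphic on it.
- By III.2.3, $\operatorname{Aut}^0(Y)$ has countable index.

Hence $\operatorname{Bim}(Y)$ is a complex Lie group with identity component $\operatorname{Aut}^0(Y)$ and countably many components. Moreover, the holomorphic maps from connected manifolds into this Lie group are exactly the holomorphic families. ∎
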